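# The spectrum and essential spectrum of every composition operator on $H^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectrum and essential spectrum of the composition operator $C_\varphi$ on $H^2$ for every holomorphic self-map $\varphi$ of the disc that is not an automorphism. No univalence or boundary regularity is assumed. The spectrum is a disc, a disc together with a geometric sequence, or a disc together with a region between two logarithmic spirals. This settles two questions of Bourdon, one positively and one negatively, and gives the correct form of a conjecture of Cowen.

## 1. Introduction

Let $\varphi$ be a holomorphic self-map of the unit disc $\mathbb D$, and let $C_\varphi f=f\circ\varphi$ act on $H^2$. Write $\sigma$, $\sigma_e$ and $r_e$ for its spectrum, essential spectrum and essential spectral radius, and put $D_r=\{|\lambda|\le r\}$.

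Nordgren [N] treated automorphisms, so **we assume throughout that $\varphi$ is not an automorphism**. Its iterates $\varphi_n$ converge to the Denjoy–Wolff point $\omega$. If $|\omega|=1$, then $\varphi$ is *hyperbolic* when $\varphi'(\omega)<1$ and *parabolic* when $\varphi'(\omega)=1$. A parabolic map has *positive step* if consecutive points of some orbit stay a positive hyperbolic distance apart, and *zero step* otherwise.

### Previous results

* **Interior fixed point.** The formula $\sigma=D_{r_e}\cup\{\varphi'(\omega)^n\}\cup\{1\}$ was known for special classes, notably power-compact operators [CS], symbols holomorphic on the closed disc [K], and univalent symbols [CM1]. The best general result I know is due to Gallardo-Gutiérrez and Matache [GM]: the formula holds with $D_{r_e}$ replaced by some connected set containing $0$.
* **Hyperbolic maps.** Cowen [C] proved that $\sigma$ is rotation invariant and contains the annulus $\varphi'(\omega)^{1/2}\le|\lambda|\le\varphi'(\omega)^{-1/2}$. It was known to be a disc under boundary regularity assumptions [K, C, H]. Recent work on semigroup generators [GZ] also assumes regularity.
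* **Parabolic maps.** Spectra were known for special families [C, B1, B2, G, GK]. Cowen conjectured that for zero step the spectrum is a region between two spirals. Bourdon [B2] disproved this with a map whose spectrum is $D_{1/3}\cup[0,1]$.

Bourdon [B2] asked whether $\sigma_e$ is always a disc when $\omega\in\mathbb D$, and whether $\sigma=\sigma_e$ whenever $|\omega|=1$.

### The result

Transfer a parabolic map to the upper half-plane $\mathbb H$ with $\omega=\infty$, and write $\varphi(w)=w+\psi(w)$. The dividing line among parabolic maps is the condition
$$\operatorname{Im}\psi(w)\ge c\min\{\operatorname{Im}w,\ |\psi(w)|\}\quad\text{for some }c>0\text{ and all }w\in\mathbb H.\tag{U}$$
For $I\subset\mathbb R$ put $\mathcal S(I)=\{e^{-t(1+is)}:t\ge0,\ s\in I\}$.

**Theorem.** *Let $\varphi$ be a holomorphic self-map of $\mathbb D$ that is not an automorphism.*

**(a)** *If $\omega\in\mathbb D$, then $\sigma_e=D_{r_e}$ and $\sigma=D_{r_e}\cup\{\varphi'(\omega)^n:n\ge1\}\cup\{1\}$.*

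**(b)** *If $\varphi$ is hyperbolic, then $\sigma=\sigma_e=D_{\varphi'(\omega)^{-1/2}}$.*

**(c)** *If $\varphi$ is parabolic and (U) fails, then $\sigma=\sigma_e=D_1$. This includes all maps of positive step.*

**(d)** *If $\varphi$ is parabolic and (U) holds, then*
$$\sigma_e=D_\rho\cup\mathcal S(I_-\cup I_+),\qquad \sigma=D_\rho\cup\mathcal S\big(\operatorname{conv}(I_-\cup I_+)\big).$$
*The number $\rho\in[0,1]$ and the compact intervals $I_\pm$ are defined from the dynamics of $\varphi$ in §4.2.*

Thus $\sigma_e$ is always a disc when $\omega\in\mathbb D$. (Its radius is $1$ for inner symbols.) Also $\sigma=\sigma_e$ for all hyperbolic and positive-step maps. For zero step this equality can fail, and §4.7 gives an example. Cowen's conjecture becomes true once a disc is added.

### Notation and standard facts

Put $T=C_\varphi$, $\tau_a(z)=(a-z)/(1-\bar az)$, $[a,z]=|\tau_a(z)|$ and $\Delta_a=\{z:[a,z]\le\frac12\}$. Let $K_a$ be the reproducing kernel and $e_a=K_a/K_a(a)$. Then $|e_a|\le2$, $|e_a|\ge\frac12$ on $\Delta_a$, and $\|e_a\|^2=1-|a|^2$. The disc algebra is $A(\mathbb D)$, and $c,C$ are positive constants that may change. Let
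$$N_n(a)=\sum_{\varphi_n(z)=a}\log\frac1{|z|}\qquad(n\ge0).$$
We use the following facts; see [CM2] for those without another reference.

1. $\|f\|^2=|f(0)|^2+\frac2\pi\int|f'|^2N_0\,dA$, and $\int_{\varphi_n^{-1}(X)}|(f\circ\varphi_n)'|^2N_0\,dA=\int_X|f'|^2N_n\,dA$. Also $N_n(a)\le-\log[a,\varphi_n(0)]$.
2. $\|T^n\|_e^2=\limsup_{|a|\to1}N_n(a)/N_0(a)$ (Shapiro [S]).
3. The spectral radius is $1$ if $\omega\in\mathbb D$, and $\varphi'(\omega)^{-1/2}$ otherwise [C].
4. If $\omega\in\mathbb D$, every eigenvalue is $1$ or a power of $\varphi'(\omega)$, and all these numbers lie in $\sigma$.
5. If $\varphi$ is hyperbolic, some holomorphic $v:\mathbb D\to\mathbb H$ satisfies $v\circ\varphi=v/\varphi'(\omega)$ (Valiron [V]). If $\varphi$ is parabolic of positive step, some holomorphic $h:\mathbb D\to\mathbb H$ satisfies $h\circ\varphi=h\pm1$ (Pommerenke [P]).

The use of sparse orbits and of $z^mH^2$ in §2 goes back to [K, CM1], and the multipliers $e^{ith}$ in §3 to [C]. The kernels in §4.3 come from Nörlund's theory of difference equations. The rescalings in §5 are in the spirit of the method of limit operators.

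## 2. Interior fixed points

We show that a bounded right inverse of $\lambda-T$ forces $N_n$ to decay like $|\lambda|^{2n}$. The main point is that finitely many test functions suffice for all backward orbits at once. Constant symbols are trivial and are excluded.

**Lemma 2.1.** *Let $\alpha>0$ and let $b_j\ge0$ be summable. There is a finite subset $\mathcal P$ of the unit ball of $A(\mathbb D)$ with the following property. If $|u|\le\frac12$, $u_j\in\overline{\mathbb D}$ and $\prod_j[u,u_j]\ge\alpha$, then some $p\in\mathcal P$ satisfies*
$$|p(u)|-\sum_jb_j|p(u_j)|>\alpha/2.$$

*Proof.* The admissible configurations form a compact set in the product topology, and for fixed $p$ the inequality is an open condition. So it suffices to treat one configuration. Choose $J$ with $\sum_{j>J}b_j<\alpha/4$. Let $p$ be the product over $j\le J$ of $\tau_{u_j}$ if $|u_j|<1$, and of $((1-\bar u_jz)/2)^s$ if $|u_j|=1$. This works for small $s>0$. ∎

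Finite configurations are included by setting the remaining $u_j$ equal to $1$.

**Lemma 2.2.** *Let $0<r<[a,\varphi_n(0)]$. Suppose $F_1,\dots,F_k\in H^2$ satisfy $\sum|F_i(z)|^2\ge A>0$ whenever $[a,\varphi_n(z)]=r$. Then $N_n(a)\le A^{-1}\log(1/r)\sum\|F_i\|^2$.*

*Proof.* Let $B$ be a finite Blaschke product formed from zeros of $\tau_a\circ\varphi_n$, so that $|B|\ge|\tau_a\circ\varphi_n|$. Let $u$ be the least harmonic majorant of $\sum|F_i|^2$. On the open set $\{[a,\varphi_n]>r\}$ the maximum principle gives $-\log|B|\le A^{-1}\log(1/r)\,u$. Evaluate at $0$ and exhaust the zeros. ∎

**Proposition 2.3.** *For $0<q<1$ and an integer $d\ge0$ there is $\eta=\eta(q,d)>0$ with the following property. Let $0<|\lambda|<1$ and $B\ge1$. Let $Z\subset H^2$ be a subspace of codimension at most $d$, and let $R:Z\to H^2$ be bounded and linear with $(\lambda-T)Rf=f$. Then*
$$N_n(a)\le C|\lambda|^{2n}(1-|a|),$$
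*with $C$ independent of $a$ and $n$, whenever $\varphi_n(0)\notin\Delta_a$ and some $g\in H^\infty$ satisfies (i) and (ii).*

*(i) $\|g\|_\infty\le B$, $\|g\|^2\le B(1-|a|)$, and $|g|\ge1$ on $\Delta_a$.*

*(ii) For each orbit $a_j=\varphi_{n+j}(z)$, $j\ge-n$, with $a_0\in\Delta_a$, there is $l\ge1$ such that*
$$[a_0,a_j]\ge\frac{1-q^{|j|}}{1+q^{|j|}}\quad(-n\le j<l),\qquad |g(a_j)|\le B(|\lambda|/2)^j\quad(0<j<l),$$
$$|R(gp)(a_l)|\le\eta|\lambda|^l\|p\|_\infty\quad\text{for all }p\in A(\mathbb D)\text{ with }gp\in Z.$$

*Proof.* For $z\in\varphi_n^{-1}(\Delta_a)$ define the atomic measure
$$\nu_z(p)=\sum_{-n\le j<l}\lambda^{-j}g(a_j)\,p(\tau_a(a_j)).$$
Its *main atom*, $j=0$, has mass of modulus at least $1$. The masses are bounded by $B|\lambda|^{|j|}$ for $j\le0$ and by $B2^{-j}$ for $j>0$. Put $f_p=g\cdot(p\circ\tau_a)$. If $f_p\in Z$, iterating $\lambda Rf_p-(Rf_p)\circ\varphi=f_p$ gives
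$$|\lambda^{n+1}Rf_p(z)-\nu_z(p)|\le\eta\|p\|_\infty.\tag{2.1}$$

Let $r=\frac{1-q}{4(1+q)}$ and $r_i=r\frac{i+1}{d+1}$ for $0\le i\le d$. Choose any points $z_i$ with $[a,\varphi_n(z_i)]=r_i$. The main atoms of the measures $\nu_{z_i}$ have mutual pseudohyperbolic distances between $r/(d+1)$ and $2r$. Every other atom is at distance at least $4r$ from its own main atom, and these distances tend to $1$ geometrically in $|j|$. Hence the product of the distances from one main atom to all other atoms of all the measures is at least some $\alpha=\alpha(q,d)>0$.

Lemma 2.1 gives a finite set $\mathcal P$, independent of $a$, $n$ and the $z_i$, and elements $p_i\in\mathcal P$ with
$$|\nu_{z_i}(p_i)|-\sum_{k\ne i}|\nu_{z_k}(p_i)|>\alpha/2.$$
Some combination $p=\sum c_ip_i$ with $\sum|c_i|=1$ has $f_p\in Z$. It satisfies $\sum_k|\nu_{z_k}(p)|>\alpha/2$. Set $\eta=\alpha/(4d+4)$. By (2.1), $|Rf_p(z_k)|>\eta|\lambda|^{-n}$ for some $k$.

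Take an $H^2$-orthonormal basis of $\{p\in\operatorname{span}\mathcal P:f_p\in Z\}$, and let $F_1,F_2,\dots$ be its images under $p\mapsto Rf_p$. These functions do not depend on the $z_i$, and $\sum\|F_j\|^2\le C(1-|a|)$. We have shown that $\sum_j|F_j|^2>\eta^2|\lambda|^{-2n}$ at one of $z_0,\dots,z_d$. Since the $z_i$ were arbitrary, there is one $k$ for which this holds on the whole set $\{[a,\varphi_n]=r_k\}$. (This is also true if one of these sets is empty.) Apply Lemma 2.2. ∎

**Proof of (a).** Conjugate so that $\omega=0$. The Schwarz–Pick bound $|\varphi(z)|\le|z|\frac{|z|+|\varphi'(0)|}{1+|\varphi'(0)||z|}$ gives $q\in(0,1)$ with
$$|\varphi(z)|\le q|z|\quad(|z|\le\tfrac12),\qquad 1-|z|\le q(1-|\varphi(z)|)\quad(|z|\ge\tfrac12).$$
Suppose $\lambda-T$ is Fredholm and $0<|\lambda|<1$. Choose $m$ with $q^m\le|\lambda|/2$. For $F\in z^mH^2$ we have $\lambda^{-k}F\circ\varphi_k\to0$ pointwise. So $\lambda-T$ maps $z^mH^2$ bijectively onto a closed subspace $Z$ of finite codimension, and its bounded inverse is given pointwise by $Rf=\sum_{k\ge0}\lambda^{-k-1}f\circ\varphi_k$.

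For $|a|$ near $1$ take $g=(2z)^m(2e_a)^{m+1}$, which satisfies (i). In (ii), let $l$ be the first index with $|a_l|<\frac12$. The separation condition follows from the geometric growth of $1-|a_j|$. For $0\le j\le l$ we have $1-|a|\le3q^j(1-|a_j|)$, so $|g(a_j)|\le Cq^{mj}$. For $j\ge l$ we have $|g(a_j)|\le Cq^{m(j-l)}(1-|a|)^{m+1}$. Hence
$$|R(gp)(a_l)|\le C(1-|a|)^{m+1}\|p\|_\infty\le C(1-|a|)|\lambda|^l\|p\|_\infty .$$
Proposition 2.3 therefore applies for all $n$ once $|a|$ is near $1$. Fact 2 gives $\|T^n\|_e\le C|\lambda|^n$, so $r_e\le|\lambda|$.

It follows that $\sigma_e=D_{r_e}$. Outside this disc the index is zero, so spectral points there are eigenvalues. Fact 4 finishes the proof. ∎

## 3. Hyperbolic maps and maps of positive step

In this section $|\omega|=1$. For $0<r<1$ put
$$X_r=\{f\in H^2:\limsup\|T^nf\|^{1/n}<r\}.$$

**Lemma 3.1.** *Let $E$ be holomorphic with $0<|E|\le1$ and $E\circ\varphi=E$. Suppose $0<r_0<r<1$ and $\|E\,T^nf\|\le Cr_0^n\|f\|$ for all $f\in X_r$ and all $n$. Then $X_r=\{0\}$.*

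*Proof.* The space $X_r$ is invariant under multiplication by $H^\infty$. If it is nonzero, Beurling's theorem shows that its closure is $\Theta H^2$ with $\Theta$ inner. By continuity,
$$\|T^n(E\Theta)\|\le Cr_0^n.\tag{3.1}$$

We claim that $\Theta$ has no zeros. It suffices to show that $0\ne f\in X_r$ and $f(a)=0$ imply $f/\tau_a\in X_r$. Take a small closed disc $\Delta$ about $a$ with $|f|>c$ on $\partial\Delta$. Let $u$ be the least harmonic majorant of $|f\circ\varphi_n|^2$. Define $v=c^2$ on $\varphi_n^{-1}(\Delta)$ and $v=\min(u,c^2)$ elsewhere. Then $v$ is superharmonic, and $|(f/\tau_a)\circ\varphi_n|^2\le C(u+v)$ with $C$ independent of $n$. For large $n$ we have $\varphi_n(0)\notin\Delta$, so $v(0)\le u(0)$. Thus $\|T^n(f/\tau_a)\|\le C\|T^nf\|$, which proves the claim.

Choose $s<1$ with $r_0^s<r$. By (3.1) and Hölder's inequality, $(E\Theta)^s\in X_r$. So $\Theta$ divides this function, which gives $|E\Theta|^s\le|\Theta|$, that is, $|E\Theta|\ge|E|^{1/(1-s)}$. Hence $|E\Theta|$ is bounded below along the orbit of $0$. This contradicts (3.1). ∎

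**Corollary 3.2.** *If $|\omega|=1$, every circle $|\lambda|=r$ with $0<r<1$ meets $\sigma$.*

*Proof.* Otherwise $X_r$ is the Riesz spectral subspace for $\sigma\cap D_r$, and Lemma 3.1 applies with $E=1$. But this subspace is nonzero, because only automorphisms induce invertible composition operators. ∎

**Proposition 3.3.** *If some holomorphic $h:\mathbb D\to\mathbb H$ satisfies $h\circ\varphi=h\pm1$, then $D_1\subset\sigma_e$.*

*Proof.* Replacing $\varphi$ and $h$ by $\overline{\varphi(\bar z)}$ and $-\overline{h(\bar z)}$ if necessary, assume the sign is $+$. For $0\le t\le2\pi$ let $E_t=e^{ith}$, and put $E=E_{2\pi}$. These are contractive multipliers with $TE_t=e^{it}E_tT$.

Suppose $\lambda-T$ is Fredholm and $0<|\lambda|<1$. Its kernel is finite dimensional and invariant under the nonconstant multiplier $E$, so it is zero. Thus $\|f\|\le M\|(\lambda-T)f\|$. Enlarge $M$ so that $1/M<\frac12\min(|\lambda|,1-|\lambda|)$, and put $r=|\lambda|+1/(2M)$.

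*Step 1: $X_r=\{0\}$.* For $f\in X_r$, the function $\Phi_f(\mu)=\sum_{n\ge0}\mu^{-n-1}T^nf$ is holomorphic near $\{|\mu|\ge r\}$ and satisfies $(\mu-T)\Phi_f(\mu)=f$. Its Taylor coefficients $\Phi_k$ at $\mu_0=r\lambda/|\lambda|$ satisfy $(\mu_0-T)\Phi_0=f$ and $(\mu_0-T)\Phi_k=-\Phi_{k-1}$. Hence $\|\Phi_k\|\le(2M)^{k+1}\|f\|$. The identity
$$E\,\Phi_f(e^{it}\mu)=e^{-it}E_t\,\Phi_{E_{2\pi-t}f}(\mu)$$
gives the same bounds for $E\Phi_f$ at every point of the circle $|\mu|=r$. So $E\Phi_f$ extends holomorphically to $|\mu|>r-1/(2M)$, with norm at most $4M\|f\|$ on the circle of radius $r_0=r-1/(4M)$. Cauchy's estimates give $\|ET^nf\|\le4Mr_0^{n+1}\|f\|$, and Lemma 3.1 applies.

*Step 2: $\varphi$ is an automorphism.* The multiplier $E$ acts on the finite-dimensional cokernel of $\lambda-T$. So there is a nonzero polynomial $Q$ in $E$ with $QH^2\subset(\lambda-T)H^2$. For $f\in H^2$ put
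$$u_t=e^{-it}E_t(\lambda-T)^{-1}QE_{2\pi-t}f,\qquad a_n=\frac1{2\pi}\int_0^{2\pi}e^{int}u_t\,dt.$$
Then $\|a_n\|\le C\|f\|$ and $(e^{it}\lambda-T)u_t=EQf$. Taking Fourier coefficients,
$$\lambda a_1-Ta_0=EQf,\qquad Ta_n=\lambda a_{n+1}\quad(n\ge1).$$
Thus $a_1\in X_r=\{0\}$, and $EQf=-Ta_0$.

With $f=z^k$ we obtain a bounded sequence $v_k\in H^2$ with $v_k\circ\varphi=EQz^k$. By the identity theorem, $v_k=v_0\chi^k$ with $\chi=v_1/v_0$. Boundedness of the sequence forces $|\chi|\le1$. So $\chi$ is a holomorphic self-map with $\chi\circ\varphi=\mathrm{id}$. By Schwarz–Pick, $\varphi$ is an automorphism, a contradiction. ∎

**Proof of (b).** Let $v$ be as in Fact 5 and $A=1/\varphi'(\omega)$. Proposition 3.3 applies to $h=\log v/\log A$. For $|\operatorname{Re}s|<\frac12$, the functions $v^sE^k\in H^2$, $k\ge0$, are independent eigenfunctions with eigenvalue $A^s$. Together with Fact 3 this proves (b). ∎

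Proposition 3.3 also proves (c) for maps of positive step.

## 4. Parabolic maps satisfying (U)

From now on $\varphi$ is parabolic. We transfer $H^2$, $K_a$, $N_n$ and $\Delta_a$ to $\mathbb H$ by a Cayley map sending $0$ to $i$ and $\omega$ to $\infty$. Write $w=x+iy$, so that $\|K_w\|^2=|w+i|^2/(4y)$.

By Julia's lemma $\operatorname{Im}\psi>0$, and the Herglotz representation of $\psi$ has no linear term. Let $\mu$ be its measure, and put
$$\varepsilon(w)=\frac{\operatorname{Im}\psi(w)}y=\int\frac{d\mu(t)}{|t-w|^2},\qquad\delta(w)=\frac{|\psi(w)|}y.$$
Then $|\psi'|\le\varepsilon\le\delta$. Consequently $\varepsilon$ and $\delta$ are nonincreasing in $y$, and their logarithms are $2$-Lipschitz for the hyperbolic metric $|dw|/y$. Both tend to $0$ as $w\to\infty$ nontangentially.

For the rest of this section, assume (U).

### 4.1. A Lipschitz model

Fix $\theta\in(0,\pi/2)$ such that $\arg\psi\in[\theta,\pi-\theta]$ wherever $\delta\le1$. If $\delta(w)$ is small, this holds on a large hyperbolic disc about $w$. Schwarz's lemma for $\log\psi$ then gives $y|\psi'/\psi|\le1-\alpha$ at $w$, for a fixed $\alpha>0$. Put $\kappa=\tan(\theta/4)$. Integrating vertically, we find $\delta_0>0$ such that
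$$\delta(w')\le C\delta(w)(y/y')^\alpha\le\tfrac12\quad\text{if }\delta(w)\le\delta_0\text{ and }y'-y\ge\kappa|x'-x|.\tag{4.1}$$
For such $w$, the orbit $w_k=\varphi_k(w)$ stays in the cone $\arg(w_k-w)\in[\theta,\pi-\theta]$, and $\delta(w_k)\asymp(y_{k+1}-y_k)/y_k$. So (4.1) gives $\sum_k\delta(w_k)^2\le C\delta(w)$.

Every orbit enters $\{\delta\le\delta_0\}$. Otherwise (U) would make $y_k$ grow geometrically, whereas $y_k\le4\|K_{w_k}\|^2\le C\|T^k\|^2$ and the spectral radius is $1$. Thus $\delta\to0$ along every orbit. In particular, (U) implies zero step.

Taylor's formula gives $\varphi'(w)\psi(w)/\psi(\varphi(w))=1+O(\delta(w)^2)$ where $\delta$ is small. Therefore
$$h'=\lim_{n\to\infty}\frac{\varphi_n'}{\psi\circ\varphi_n}$$
exists locally uniformly on $\mathbb H$, and $h'\psi=1+O(\delta)$ where $\delta$ is small. For a primitive $h$, the difference $h\circ\varphi-h$ is constant. Evaluating it far along an orbit shows that $h\circ\varphi=h+1$.

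Fix a sufficiently small $\delta_1>0$ and define
$$b(x)=\inf\{y'+\kappa|x-x'|:\delta(x'+iy')<\delta_1\},\qquad V=\{y>b(x)\}.$$
The function $b$ is $\kappa$-Lipschitz. We have $\delta\le C\delta_1$ on $V$ and $\delta\ge\delta_1$ off $V$. By (4.1), $\delta$ cannot stay this small on a whole vertical ray starting at $\mathbb R$, so $b>0$. The domain $V$ is forward invariant and absorbs every orbit.

With $Y=b(x_0)+|x-x_0|$, the Lipschitz bound for $\log\delta$ and (4.1) give $c(b(x_0)/Y)^2\le\delta(x+iY)\le C(b(x)/Y)^\alpha$. Hence
$$b(x)\ge c\,b(x_0)\big(1+|x-x_0|/b(x_0)\big)^{-C}.\tag{4.2}$$

For small $\delta_1$, on $\overline V$ the argument of $h'$ is within $\pi/2-3\theta/4$ of $-\pi/2$, and $|h'|\ge1/y$. Any two points of $\overline V$ are joined in $\overline V$ by a segment or by a $\kappa$-Lipschitz graph. Along such a path, $|\int h'\,dw|\ge\sin(\theta/2)\int|h'||dw|$. So $h$ is injective and proper on $\overline V$. It maps $\partial V$ onto a Lipschitz graph $\Gamma$ and $V$ onto the domain $\Omega$ to its right:
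$$\Gamma=\{\gamma(t)+it:t\in\mathbb R\},\qquad\Omega=\{\zeta:\operatorname{Re}\zeta>\gamma(\operatorname{Im}\zeta)\}.$$

We identify functions on $\overline V$ and on $\overline\Omega$ through $\zeta=h(w)$. Since $\Omega$ is a Lipschitz domain and $|h'|\ge 1/y$, Schwarz–Pick gives $d_{\mathbb H}(w,w')\le C\log(2+|\zeta-\zeta'|)$ on $\overline V$. Thus each of the functions $y$, $\|K_w\|$, $\delta$ and $|h'|$ is *moderate*, meaning that
$$u(\zeta)\le(2+|\zeta-\zeta'|)^Cu(\zeta')\qquad(\zeta,\zeta'\in\overline\Omega).$$
In particular, $H^2$ functions and their derivatives have polynomial growth on $\overline\Omega$.

Let $V_m=\varphi_m(V)$, which corresponds to $\Omega+m$. Then $\delta\le C/m$ on $V_m$ by Schwarz–Pick, and $\delta$ is bounded below off each $V_m$.

### 4.2. The invariants

Let $I_\pm$ be the set of limit points of
$$\frac{\gamma(t')-\gamma(t)}{t'-t}\qquad\text{as }t,t'\to\pm\infty\text{ and }t'-t\to+\infty .$$
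Each is a nested intersection of compact intervals, hence a compact interval, possibly a point. Define
$$A_n=\sup_{a\notin V}\frac{N_n(a)}{N_0(a)},\qquad\rho=\limsup_{n\to\infty}A_n^{1/(2n)}.$$
For large $n$ the point $\varphi_n(i)$ is hyperbolically far from $\mathbb H\setminus V$, so Fact 1 gives $A_n\le C\|K_{\varphi_n(i)}\|^2\le C\|T^n\|^2$. Hence $\rho\le1$.

Call $\beta$ an *exponent* of $\lambda$ if $e^{-\beta}=\lambda$. Let $\mathcal B=\mathcal B(\lambda)$ be the finite set of exponents with $\operatorname{Re}\beta>0$ whose slope $\operatorname{Im}\beta/\operatorname{Re}\beta$ lies in the gap between $I_-$ and $I_+$. It is empty if the intervals meet. We write $I<I'$ when $I$ lies strictly to the left of $I'$.

### 4.3. The difference equation

**Lemma 4.1.** *Let $0<|\lambda|\le1$, $\lambda\notin\mathcal S(I_-\cup I_+)$ and $m\ge2$. Consider*
$$\lambda F(\zeta)-F(\zeta+1)=f(\zeta),$$
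*where $f$ is holomorphic near $\overline\Omega$, $F$ is holomorphic on $\Omega+m$, and both have polynomial growth.*

*(i) If $\mathcal B=\emptyset$ or $I_+<I_-$, there is at most one solution. It exists exactly when $\int_\Gamma e^{\beta\zeta}f\,d\zeta=0$ for all $\beta\in\mathcal B$.*

*(ii) If $I_-<I_+$, a solution always exists. The homogeneous solutions are spanned by the functions $e^{-\beta\zeta}$, $\beta\in\mathcal B$, which decay exponentially on $\Omega$.*

*In both cases, when solutions exist there is one, $Sf$, depending linearly on $f$ and satisfying*
$$|Sf(\zeta)|\le C\int_{\Omega+m-1}e^{-c|u-\zeta|}|f(u)|\,dA(u).\tag{4.3}$$

*Proof.* For each sign choose an exponent $\beta^\pm$ such that $\operatorname{Im}\beta^\pm<s\operatorname{Re}\beta^\pm<\operatorname{Im}\beta^\pm+2\pi$ for all $s\in I_\pm$. Put
$$k^\pm(u)=\frac{e^{\beta^\pm u}}{1-e^{-2\pi iu}}.$$
Then $k^\pm(u-1)=\lambda k^\pm(u)$, the residue at $0$ is $1/(2\pi i)$, and $k^+-k^-$ equals $\sum_{\beta\in\mathcal B}e^{\beta u}$ up to sign. Away from the integers, $k^\pm(u)$ is $O(|e^{\beta^\pm u}|)$ for $\operatorname{Im}u\le0$ and $O(|e^{(\beta^\pm+2\pi i)u}|)$ for $\operatorname{Im}u\ge0$.

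Let $\Gamma_\zeta$ be the horizontal translate of $\Gamma$ through $\zeta-\frac12$, oriented downward. For $u\in\Gamma_\zeta$, the difference $u-\zeta$ stays away from the integers. Long chords of the upper half of $\Gamma$ have slopes near $I_+$, and those of the lower half have slopes near $I_-$. Splitting arcs at the real axis, we obtain
$$|k^\pm(u-\zeta)|\le Ce^{-c|u-\zeta|}\qquad(u\in\Gamma_\zeta)$$
in each of these situations:

* $\mathcal B=\emptyset$;
* $I_+<I_-$ and $\pm\operatorname{Im}\zeta\ge0$;
* $I_-<I_+$ and $\pm\operatorname{Im}u\ge0$.

(i) For $\beta\in\mathcal B$, the function $e^{\beta u}$ decays exponentially along $\Gamma$. The integral conditions are necessary, by a shift of contour. The integrals
$$F^\pm(\zeta)=\lambda^{-1}\int_{\Gamma_\zeta}k^\pm(u-\zeta)f(u)\,du$$
converge for all $\zeta\in\Omega+m$. They are holomorphic, because small translations of the contour do not change them. They solve the equation, by the residue theorem between $\Gamma_\zeta$ and $\Gamma_\zeta+1$. If the integral conditions hold, then $F^+=F^-$, and we call this function $Sf$.

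If $F$ is a homogeneous solution, then $k^+(u-\zeta)F(u)$ is $1$-periodic in $u$. The same residue calculation gives $F(\zeta)=0$.

(ii) Here $\operatorname{Re}(\beta\zeta)\ge c|\zeta|-C$ on $\Omega$ for $\beta\in\mathcal B$. Let $u_\zeta$ be the real point of $\Gamma_\zeta$, let $\Gamma^\pm_\zeta$ be its upper and lower halves, and let $u_0=\gamma(0)+m-\frac12$. Define
$$\lambda Sf(\zeta)=\sum_\pm\int_{\Gamma^\pm_\zeta}k^\pm(u-\zeta)f(u)\,du+\int_{u_\zeta}^{u_0}(k^+-k^-)(u-\zeta)f(u)\,du.$$
The last term makes this expression invariant under small translations of $\Gamma_\zeta$. As before, $Sf$ is a holomorphic solution. The last kernel is also $O(e^{-c|u-\zeta|})$, because for $\beta\in\mathcal B$ and $u_0\le u\le u_\zeta$,
$$\operatorname{Re}\big(\beta(\zeta-u)\big)\ge c|\operatorname{Im}\zeta|-C+(u_\zeta-u)\operatorname{Re}\beta .$$
For a homogeneous solution $F$, apply the residue theorem to the two half-strips between $\Gamma_\zeta$ and $\Gamma_\zeta+1$. By periodicity, $F(\zeta)$ equals $\int_{u_1}^{u_1+1}(k^+-k^-)(u-\zeta)F(u)\,du$ for any fixed large real $u_1$. This lies in the stated span.

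In both cases (4.3) follows from the kernel bounds and the sub-mean value property of $|f|$. ∎

### 4.4. Outside the disc $D_\rho$

**Lemma 4.2.** *If $\rho<|\lambda|\le1$ and $\lambda\notin\mathcal S(I_-\cup I_+)$, then $\lambda-T$ is Fredholm. It is invertible if $\mathcal B=\emptyset$. Its index is $\#\mathcal B$ if $I_-<I_+$, and $-\#\mathcal B$ if $I_+<I_-$.*

*Proof.* Let $f\in H^2$ and let $F$ be any solution from Lemma 4.1 with $m=2$. The equation $\lambda F-F\circ\varphi=f$ extends $F$ holomorphically from $V_2$ to $\mathbb H$. We show that $F\in H^2$. Call $\int_X|F'|^2N_0\,dA$ the energy of $F$ on $X$.

In the variable $\zeta$, the difference $F'-S(f')$ is a homogeneous solution, so it decays exponentially. Outside a compact set, $N_0$ is comparable to the moderate weight $\|K_w\|^{-2}$. So (4.3) and Young's inequality show that $F$ has finite energy on $V_2$. By the equation and Fact 1, it has finite energy on $W=\varphi^{-1}(V)\subset\varphi_3^{-1}(V_2)$.

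For $w\notin W$, let $n\ge1$ be the last index with $\varphi_n(w)\notin V$. Then $\varphi_n(w)\in W\setminus V$, and
$$F'(w)=\sum_{k<n}\lambda^{-k-1}(f\circ\varphi_k)'(w)+\lambda^{-n}(F\circ\varphi_n)'(w).$$
Hence, off $W$,
$$|F'|\le\sum_{k\ge0}|\lambda|^{-k-1}\Big(\mathbf 1_{\{\varphi_k\notin V\}}|(f\circ\varphi_k)'|+\mathbf 1_{\{\varphi_k\in W\setminus V\}}|(F\circ\varphi_k)'|\Big).$$
By Fact 1 each term lies in $L^2(N_0\,dA)$, with norm $O(|\lambda|^{-k}A_k^{1/2})$ for large $k$. These norms are summable, so $F\in H^2$.

Lemma 4.1 therefore describes the kernel and range of $\lambda-T$. It remains to show that the bounded functionals in case (i) are linearly independent on $H^2$. Suppose a combination vanishes, and put $E=\sum c_\beta e^{\beta h}h'$. Testing on $1/(w-\xi)$ shows that $\int_{\partial V}E(w)(w-\xi)^{-1}dw$ vanishes for $\operatorname{Im}\xi<0$, hence everywhere below $\partial V$. By the jump formula it equals $2\pi iE(\xi)$ in $V$. So $E$ is bounded along every orbit in $V$. But $\sum c_\beta e^{\beta h}$ is multiplied by $1/\lambda$ at each step, $|\lambda|<1$, and $|h'|$ is moderate. Hence all $c_\beta$ vanish. ∎

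### 4.5. Inside the disc $D_\rho$

**Lemma 4.3.** *If $0<|\lambda|<1$, $\lambda\notin\mathcal S(I_-\cup I_+)$ and $\lambda-T$ is Fredholm, then $\rho\le|\lambda|$.*

*Proof.* For $a\notin V$ put $u_a(w)=2i\operatorname{Im}a/(w-\bar a)$. Then $|u_a|\le2$ on $\mathbb H$ and $|u_a|\ge\frac12$ on $\Delta_a$. If $|u_a(w)|>\frac14$, then $\delta(w)\ge\delta(x+8i\operatorname{Im}a)\ge c\delta_1$. So we can fix $m$, independent of $a$, with $|u_a|\le\frac14$ on $V_{m-1}$. By (U) there is $q<1$ with $\operatorname{Im}w\le q\operatorname{Im}\varphi(w)$ off $V_m$.

Let $R$ be a bounded right inverse of $\lambda-T$ on its range. The differences $Rf-Sf$ lie in a finite-dimensional space. So $Rf=Sf$ on $V_m$ for all $f$ in a subspace $Z$ of some finite codimension $d$.

Fix $k$ with $q^k\le|\lambda|/2$. We apply Proposition 2.3 with $g=2e_a(2u_a)^N$, where $N\ge k$, and with $l$ the first index for which $a_l\in V_m$. Heights grow geometrically up to time $l$. This gives the separation condition, and also $|u_a(a_j)|\le6q^j$ for $0\le j\le l$. On $V_{m-1}$,
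$$|g(w)|\le4\cdot2^{k-N}(4\operatorname{Im}a/\operatorname{Im}w)^k .$$
Since $\operatorname{Im}w$ is moderate, (4.3) gives
$$|R(gp)(a_l)|\le C2^{-N}(\operatorname{Im}a/\operatorname{Im}a_l)^k\|p\|_\infty\le C2^{-N}|\lambda|^l\|p\|_\infty,$$
with $C$ independent of $N$. Choose $N$ with $C2^{-N}\le\eta(q,d)$, and then choose $B$. For large $n$ we have $\varphi_n(i)\in V_m$, so $\varphi_n(i)\notin\Delta_a$. The proposition yields $A_n\le C|\lambda|^{2n}$. ∎

### 4.6. The spirals

**Lemma 4.4.** *If $I=I_+$ or $I=I_-$ is not a single point, then $\mathcal S(I)\subset\sigma_e$.*

*Proof.* Since $\sigma_e$ is closed, it suffices to treat $\lambda=e^{-\beta}$, where $\beta=t(1+is)$, $t>0$, and $s$ is interior to $I$. Suppose $\lambda-T$ is Fredholm.

Put $m(\zeta)=|e^{\beta\zeta}|\|K_w\|$ on $\Gamma$. Arbitrarily far out, $\Gamma$ has long arcs across which $m$ increases by an arbitrarily large factor, and others across which it decreases by such a factor. So there are arcs $\Gamma_n\subset\Gamma$ tending to infinity, with maximum points $\zeta_n=h(w_n)$ of $m$, such that $m=o(m(\zeta_n))$ at both endpoints. In particular, the distance from $\zeta_n$ to the endpoints tends to infinity. Define
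$$\nu_n(f)=\frac1{m(\zeta_n)}\int_{\Gamma_n}e^{\beta\zeta}f\,d\zeta .$$

By Cauchy's theorem, $\nu_n((\lambda-T)F)$ reduces to integrals over two unit segments at the endpoints. Hence $\|\nu_n\circ(\lambda-T)\|\to0$. On $\partial V$ we have $|d\zeta|\asymp|dw|/y$. So by (4.2), $\nu_n(f)\to0$ whenever $f=O(|w+i|^{-N})$, for a fixed large $N$. Such $f$ are dense. If $\|\nu_n\|$ were bounded below along a subsequence, then $\nu_n/\|\nu_n\|$ would be weakly null, contradicting the Fredholm property. Therefore $\|\nu_n\|\to0$.

Rescale by $v=(w-x_n)/y_n$, and let $\gamma_n$ be the rescaled arc of $\partial V$. It is a $\kappa$-Lipschitz graph through $i$. For fixed $\xi$ in the lower half-plane, the functions
$$\|K_{w_n}\|\,\frac{w+i}{w_n+i}\,\frac{(v+i)^{-N}}{v-\xi}$$
are bounded in $H^2$. Applying $\nu_n$ to them gives
$$U_n(\xi):=\int_{\gamma_n}\frac{E_n(v)}{v-\xi}\,dv\to0,\qquad E_n=e^{\beta(h-\zeta_n)}\frac{dh}{dv}\,\frac{w+i}{w_n+i}\,(v+i)^{-N}.$$
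The maximality of $m(\zeta_n)$ gives $|E_n|\le C(\operatorname{Im}v)^{-1/2}|v+i|^{-N}$ on $\gamma_n$. So (4.2) gives $\int_{\gamma_n}|E_n||dv|\le C$ for $N$ large.

Continue $U_n$ from below $\gamma_n$ to the fixed domain
$$\{|\operatorname{Re}v|<\tfrac14\}\cup\{\operatorname{Im}v>1+2\kappa|\operatorname{Re}v|\}.$$
Above $\gamma_n$ the continuation is $U_n-2\pi iE_n$. The continuations are locally uniformly bounded: the estimate $h'\psi=1+O(\delta)$ controls $E_n$, and near $\gamma_n$ we may push the contour upward. By Vitali's theorem they tend to $0$ locally uniformly.

For fixed $j\ge1$, the rescaled points $v_{n,j}$ corresponding to $\varphi_j(w_n)$ lie in a compact subset of this domain. Their distance from $\gamma_n$ is bounded below independently of $n$ and $j$. Hence $\limsup_n|E_n(v_{n,j})|\le C$, with $C$ independent of $j$. But moderateness gives $|E_n(v_{n,j})|\ge c\,e^{tj}(2+j)^{-C}$. This is a contradiction for large $j$. ∎

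**Proof of (d).** Lemma 4.2 and Fact 3 give $\sigma_e\subset D_\rho\cup\mathcal S(I_-\cup I_+)$. If $\rho>0$, Lemmas 4.3 and 4.4 show that $\sigma_e$ contains the interior of $D_\rho$ apart from $0$ and at most two curves. So it contains $D_\rho$.

It remains to treat the part of a spiral $\mathcal S(\{s\})$ with $\rho<|\lambda|<1$, when one of the intervals equals $\{s\}$. Call the other interval $I'$. If $I'$ is not a point, then $\mathcal S(I')\subset\sigma_e$ is already known. This leaves two cases.

*The case $s\notin I'$.* Take $\lambda$ on the spiral and outside $\mathcal S(I')$. Small rotations of $\lambda$ in the two directions give values of $\#\mathcal B$ that differ by one. By Lemma 4.2 the index jumps, so $\lambda\in\sigma_e$. If $I'$ is a point, the isolated crossings of the two spirals are covered by closure.

*The case $I'=\{s\}$.* Outside $D_\rho$ and off the spiral, $\lambda-T$ is invertible. Suppose it is Fredholm at a point of the spiral. By the analytic Fredholm theorem it is invertible in a punctured neighbourhood of that point. The spiral meets each circle $|\lambda|=r<1$ exactly once, so one such circle misses $\sigma$. This contradicts Corollary 3.2.

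Taking closures gives the formula for $\sigma_e$. The formula for $\sigma$ then follows from Lemma 4.2. ∎

### 4.7. An example with $\sigma\ne\sigma_e$

Let $\varphi(w)=(\sqrt w+e^{i\pi/4})^2$, one of Cowen's sector maps. Write $w=i\zeta^2$ with $|\arg\zeta|<\pi/4$. Then $\varphi$ becomes $\zeta\mapsto\zeta+1$ and $\psi=i(2\zeta+1)$. So (U) holds, and we may take $h=\zeta$. The domain $\Omega$ lies in the sector and contains a translate of it. Hence $I_\pm=\{\pm1\}$ and $\rho=0$.

The theorem recovers Cowen's formula $\sigma=\{0\}\cup\mathcal S([-1,1])$, and shows that
$$\sigma_e=\{0\}\cup\{e^{-(1\pm i)t}:t\ge0\}.$$
For instance, $e^{-1}-C_\varphi$ is Fredholm of index $1$.

## 5. Parabolic maps for which (U) fails

Assume that (U) fails and that $\lambda-T$ is Fredholm for some $0<|\lambda|<1$. We shall prove that $\varphi$ has positive step. This contradicts Fact 5 and Proposition 3.3, and so proves (c).

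There are $M\ge1$ and a finite-rank operator $P$ with
$$\|\nu\|\le M\|(\bar\lambda-T^*)\nu\|+\|P\nu\|\qquad(\nu\in H^2).\tag{5.1}$$

**Rescaling.** Let $\mathcal H$ be the usual Hardy space of $\mathbb H$, with kernel $K^0_{w'}(w)=i/(2(w-\bar w'))$. Then
$$K_{w'}(w)=(w+i)\overline{(w'+i)}\,K^0_{w'}(w).$$
Suppose $\xi\in\mathbb R$ and $\eta>0$ vary with $\eta/|\xi+i|\to0$. The vectors $\eta^{1/2}K_{\xi+\eta v}/\overline{(\xi+i)}$ then tend weakly to $0$, and their inner products tend to those of the $K_v^0$. Vectors with centres $\xi,\xi'$ are asymptotically orthogonal if $|\xi-\xi'|/\eta\to\infty$.

Since $T^*K_w=K_{\varphi(w)}$, inequality (5.1) passes to such limits for finite combinations of kernels, provided the ratios $(\xi+i)/(\xi'+i)$ tend to $1$. The term with $P$ disappears.

### 5.1. A lemma on sequences of maps

**Lemma 5.1.** *Let $\chi_j$, $j\le0$, be holomorphic self-maps of $\mathbb H$ with $\operatorname{Im}\chi_j(v)\ge\operatorname{Im}v$. Let $B\ge1$, and suppose $\operatorname{Im}\chi_j(v)\le\operatorname{Im}v+B$ for $j<0$ and $\operatorname{Im}v\ge1$. Suppose that for every $f=(f_j)_{j\le0}\in\ell^2(\mathcal H)$ there is $F=(F_j)_{j\le1}\in\ell^2(\mathcal H)$ with*
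$$\lambda F_j-F_{j+1}\circ\chi_j=f_j\quad(j\le0),\qquad\|F\|\le M\|f\|.$$
*Then $\operatorname{Im}\chi_0(i)\le M^2$.*

*Proof.* For $j<0$, Schwarz–Pick gives $|\chi_j'-1|\le\frac12$ on $\operatorname{Im}v\ge2B$. By the contraction principle, each point of height $y\ge3B$ has a $\chi_j$-preimage of height at least $y-B$.

Put $\beta=-\log|\lambda|$ and fix an integer $J>16M^4+1$. Consider orbit segments $v_{j+1}=\chi_j(v_j)$ that use only maps with $j<0$. Let $D\in[0,JB]$ be the upper limit of the height gained in $J$ steps, over all such segments, as the starting height tends to infinity. Put $\mathcal H_t=e^{itv}\mathcal H$.

*Claim. If $t\ge0$, $tD<\beta J$ and $f_j\in\mathcal H_t$ for all $j<0$, then $F_j\in\mathcal H_t$ for all $j\le0$.*

Choose $D'>D$ with $tD'<\beta J$. Starting from a point $v$ of large height, iterate
$$F_j(v)=\lambda F_{j-1}(v')-f_{j-1}(v'),\qquad\chi_{j-1}(v')=v,$$
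for as long as the height exceeds a fixed large level. After $k$ steps the height has dropped by at most $kD'/J+JB$. At heights at least $1$, the $F_j$ are uniformly bounded and $|f_j(v)|\le Ce^{-t\operatorname{Im}v}$. Therefore
$$|F_j(v)|\le Ce^{-t\operatorname{Im}v}\sum_{k\ge0}e^{-k(\beta-tD'/J)}.$$
The claim follows from the Paley–Wiener theorem.

Now take a segment of $2J$ steps, relabelled $v_0,\dots,v_{2J}$, with heights $y_j$. For $0\le p<q\le2J$,
$$\sum_{p\le j<q}\lambda^{-j-1}f_j(v_j)=\lambda^{-p}F_p(v_p)-\lambda^{-q}F_q(v_q).$$
Put $a_j=e^{\beta j-ty_j}y_j^{-1/2}$. Taking the supremum over the unit ball of $\ell^2(\mathcal H_t)$ and using the claim gives
$$\sum_{p\le j<q}a_j^2\le M^2(a_p^2+a_q^2).$$
Let $a=\max(a_0,a_{2J})$. The case $p=0$, $q=2J$ supplies indices $p\le J<q$ with $a_p^2,a_q^2\le2M^2a^2/(J-1)$. Applying the inequality to those indices gives
$$a_J\le\tfrac12\max(a_0,a_{2J}).\tag{5.2}$$

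Suppose $D>0$. By continuity, (5.2) also holds for $t=\beta J/D$. Choose segments of $J$ steps whose heights tend to infinity and whose gains tend to $D$, and extend each one $J$ steps backward. Then $a_{2J}/a_J\to1$ and $\liminf a_J/a_0\ge1$, contradicting (5.2). So $D=0$.

Finally, take $f_j=0$ for $j<0$ and $f_0=K_i^0$. The claim gives $F_0\in\bigcap_t\mathcal H_t=\{0\}$, so $K_i^0=-F_1\circ\chi_0$. Evaluating at $i$ gives $\|K_i^0\|\le M\|K^0_{\chi_0(i)}\|$, which is the assertion. ∎

### 5.2. Decay of the singular scale

Define
$$Y(x)=\sup\{y>0:\varepsilon(x+iy)\ge M^2\},$$
with $\sup\emptyset=0$. The integral formula for $\varepsilon$ gives
$$\mu([x-\eta,x+\eta])\le2M^2\eta^2\qquad\text{if }\eta>0\text{ and }\eta\ge Y(x).\tag{5.3}$$

**Lemma 5.2.** *There are $\varepsilon_0>0$ and $R\ge1$ with the following property. If $\varepsilon(w_0)\le\varepsilon_0$, $\frac12\le\delta(w_0)\le2$, $\operatorname{Re}\psi(w_0)>0$ and $|x-x_0|\le2y_0$, then*
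$$Y(x)\le\tfrac12\sup_{[x-Ry_0,\,x]}Y.$$

*Proof.* Otherwise there is a sequence of counterexamples with $\varepsilon(w_0)\to0$ and $R\to\infty$. We suppress its index. Put $\eta=Y(x)>0$. Then $\varepsilon(x+i\eta)=M^2$, and $Y\le2\eta$ on $[x-Ry_0,x]$.

The Lipschitz bound for $\log\varepsilon$ gives $\eta/y_0\to0$. Also $y_0/|w_0+i|\to0$: no subsequence of the $w_0$ stays in a compact subset of $\mathbb H$, since $\varepsilon>0$, and none tends to infinity nontangentially, since $\delta(w_0)\ge\frac12$.

Fix $L$. Split the integral for $\varepsilon$ into $[x-Ry_0,x]$ and its complement, and use (5.3) on the first part. This gives
$$\varepsilon(u+iy)\le C\eta/y+o(1)\qquad(x-Ly_0\le u\le x-y_0/4,\ \ \eta\le y\le y_0),\tag{5.4}$$
with $C$ depending only on $M$. Integrating $|\psi'|\le\varepsilon$ gives $\psi(u+i\eta)=\delta(w_0)y_0+o(y_0)$, uniformly for these $u$.

Put $\xi_0=x$ and $\xi_1=\operatorname{Re}\varphi(x+i\eta)$. For each fixed $j<0$, the intermediate value theorem eventually provides a real $\xi_j$ with
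$$\operatorname{Re}\varphi(\xi_j+i\eta)=\xi_{j+1},\qquad\xi_{j+1}-\xi_j\asymp y_0 .$$
Along a diagonal subsequence, the maps $v\mapsto(\varphi(\xi_j+\eta v)-\xi_{j+1})/\eta$ converge to self-maps $\chi_j$ of $\mathbb H$, for all $j\le0$. By (5.4) they satisfy the height conditions of Lemma 5.1, and $\operatorname{Im}\chi_0(i)=1+M^2$.

Since $|\psi'|\le M^2$ above $x+i\eta$, we have $\xi_1-\xi_0=O(y_0)$. So all ratios $(\xi_j+i)/(\xi_0+i)$ tend to $1$. The kernels at the centres $\xi_j$, $j\le0$, become mutually orthogonal. Those at $\xi_1$ need not be orthogonal to the others, and separating them costs a factor $\sqrt2$. We take $M$ at the outset so large that (5.1) holds with $M/\sqrt2$.

Rescaling (5.1) now gives, for finite combinations $\nu_j$ of the kernels $K_v^0$ with only finitely many nonzero and $\nu_1=0$,
$$\sum_{j\le0}\|\nu_j\|^2\le M^2\sum_{j\le1}\|\bar\lambda\nu_j-C^*_{\chi_{j-1}}\nu_{j-1}\|^2,\qquad\text{where }C_\chi^*K_v^0=K^0_{\chi(v)}.$$
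By the Hahn–Banach theorem, this gives the solvability hypothesis of Lemma 5.1. That lemma yields $\operatorname{Im}\chi_0(i)\le M^2$, a contradiction. ∎

We keep $R$ fixed and decrease $\varepsilon_0$ as needed below.

### 5.3. Following a nearly horizontal orbit

**Lemma 5.3.** *There is a sequence of points with $\delta=1$ and $\varepsilon\to0$.*

*Proof.* Suppose $\varepsilon\ge c$ on $\{\delta=1\}$. By monotonicity in $y$, the same holds on $\{\delta\ge1\}$. Let $U=\{\delta<1\}$. On $\partial U\cap\mathbb H$ we have $\sin\arg\psi\ge c$.

If $x\in\partial U\cap\mathbb R$, monotonicity gives $|\psi(x+iy)|\le y$ for all $y>0$. Such $x$ form a null set, since $\psi$ is a nonzero function of the Nevanlinna class. The maximum principle for the bounded harmonic function $\arg\psi$ allows this exceptional set and the point $\infty$. So $\sin\arg\psi\ge c$ on $U$. Thus (U) holds, contrary to assumption. ∎

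Let $w_0$ run through this sequence; $o(1)$ refers to it. After the reflection $w\mapsto-\bar w$, which conjugates $\lambda$, we may assume $\operatorname{Re}\psi(w_0)>0$. Put
$$w_j=\varphi_j(w_0)=x_j+iy_j,\qquad d_j=\frac{|w_{j+1}-w_j|}{\sqrt{y_jy_{j+1}}}=\frac{\delta(w_j)}{\sqrt{1+\varepsilon(w_j)}}.$$
By Schwarz–Pick, $d_j$ is nonincreasing, and $d_0=1-o(1)$. Let $N$ be the first index with $\varepsilon(w_N)>\varepsilon_0$ or $d_N<\frac34$. If there is no such index, then $\varphi$ has positive step and we are done. So assume that $N$ is always finite.

For $j<N$ we have $\frac34\le\delta(w_j)\le2$ and $\psi(w_{j+1})=(1+O(\varepsilon_0))\psi(w_j)$. Hence $\operatorname{Re}\psi$ stays positive, and
$$y_j/2\le x_{j+1}-x_j\le2y_j,\qquad y_j\le y_{j+1}\le(1+\varepsilon_0)y_j.\tag{5.5}$$

Let $Z_j=\sup_{[x_j,x_N]}Y$ and $m=\lceil4R\rceil$, and assume $(1+\varepsilon_0)^m\le2$. Lemma 5.2 gives $Z_j\le\frac12Z_{j-m}$ for $m\le j<N$. So $Z_0$ equals the supremum of $Y$ over the first $\min(m,N)$ steps, which is $o(y_0)$. By (5.3),
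$$\sum_{j<N}\frac{\mu([x_j,x_{j+1}])}{y_j^2}\le C\sum_{j<N}\frac{Z_j}{y_j}=o(1).\tag{5.6}$$

Next we bound the loss in $d_j$. With $a=1/(t-w_j)$ and $a'=1/(t-w_{j+1})$, the Herglotz formula gives
$$\frac{d_{j+1}}{d_j}=\frac{|1+\int aa'\,d\mu|}{\sqrt{(1+\int|a|^2d\mu)(1+\int|a'|^2d\mu)}}\ge1-\frac12\int|a-\overline{a'}|^2d\mu\ge1-C\int\frac{y_j^2\,d\mu(t)}{|t-w_j|^4}.$$
By (5.5), the sum of the $y_j$ over those $j<N$ with $|t-w_j|\le r$ is at most $Cr$. Dyadic summation gives
$$\sum_{j<N}\frac{y_j^2}{|t-w_j|^4}\le\frac C{\min_{j<N}|t-w_j|^2}.$$
The orbit lies on a Lipschitz graph of small slope. So $\min_{j<N}|t-w_j|$ is comparable to $|t-w_0|$ for $t<x_0$, to $y_k$ for $t\in[x_k,x_{k+1}]$, and to $|t-w_{N-1}|$ for $t>x_N$. Using (5.6), we get
$$d_N\ge1-C\varepsilon_0-o(1),$$
with an absolute constant $C$. For small $\varepsilon_0$ this exceeds $\frac34$. Therefore the orbit was stopped because
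$$\varepsilon_0<\varepsilon(w_N)\le C\varepsilon_0 .$$

### 5.4. The orbit cannot stop

Along a subsequence, the maps $(\varphi(x_N+y_Nv)-x_N)/y_N$ converge to a map $\chi(v)=v+p(v)$. Here $p$ is a Herglotz function with
$$|p(i)|\ge\tfrac34,\qquad\operatorname{Re}p(i)>0,\qquad\varepsilon_0\le\operatorname{Im}p(i)\le C\varepsilon_0 .$$
Since $\varepsilon(x_0+iy_N)\le\varepsilon(w_0)\to0$ while $\varepsilon(w_N)>\varepsilon_0$, we have $(x_N-x_0)/y_N\to\infty$. So (5.6) shows that the measure $\tilde\mu$ of $p$ vanishes on $(-\infty,0)$.

Vertical integration from $w_j$ gives $\operatorname{Re}\psi(x_j+iy_N)\ge-\varepsilon_0y_N$ for $j<N$. So $\operatorname{Re}p(x+i)\ge-\varepsilon_0$ along a sequence $x\to-\infty$, and $p$ has no linear term. Hence $\tilde\mu\ne0$. Put $b=\min\operatorname{supp}\tilde\mu\ge0$.

The integral formula for $p'$ gives $|p'|\le C\varepsilon_0$ on $(-\infty,-1]$ and on the segment from $-1$ to $i$. In particular $p(-1)>0$. Thus $\chi$ maps $(-\infty,b)$ increasingly onto $(-\infty,\chi(b-))$, where $\chi(b-)>b$. Write $\chi^{-1}$ for this real-analytic inverse. Every backward orbit under it eventually stays in $(-\infty,-1]$, and grows at most linearly.

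Since $\delta(w_N)\ge\frac34$, we may assume that one of two cases holds.

* **Case A:** $y_N/|w_N+i|\to0$. By rescaling, (5.1) holds for $\chi$ and the kernels $\tilde K_v=K_v^0$, with $P=0$.
* **Case B:** $w_N$ converges in $\mathbb H$. Then $\chi$ is an affine conjugate of $\varphi$. Let $\tilde K_v$ be the original kernels in the new coordinate. The term with $P$ is negligible for normalized kernels at points tending to $\mathbb R$.

In both cases $\|\tilde K_v\|=|\ell(v)|/(2\sqrt{\operatorname{Im}v})$, where $\ell$ is affine and has no zero on $\overline{\mathbb H}$.

For $v$ near a real point $x<\chi(b-)$, put $v_{-j}=\chi^{-j}(v)$ and
$$\nu_v=\sum_{j=0}^l\bar\lambda^j\tilde K_{v_{-j}},\qquad\text{so that}\qquad(\bar\lambda-C_\chi^*)\nu_v=\bar\lambda^{l+1}\tilde K_{v_{-l}}-\tilde K_{\chi(v)}.$$
Since $\chi'\le1+C\varepsilon_0<|\lambda|^{-2}$ on $(-\infty,-1]$, we have
$$\lim_{l\to\infty}\ \lim_{v\to x}\ |\lambda|^l\,\|\tilde K_{v_{-l}}\|/\|\tilde K_v\|=0.\tag{5.7}$$
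If $x\ge b$, all the points $v_{-j}$ with $j\ge1$ have limits less than $b$. Their kernels are therefore asymptotically orthogonal to $\tilde K_v$, and $\liminf_{v\to x}\|\nu_v\|/\|\tilde K_v\|\ge1$. Taking $x=b$, we conclude from (5.1) and (5.7) that
$$\liminf_{v\to b}\|\tilde K_{\chi(v)}\|/\|\tilde K_v\|\ge1/M.\tag{5.8}$$

In Case A, (5.8) says that $\operatorname{Im}\chi(v)\le C\operatorname{Im}v$ near $b$. Then $\tilde\mu$ vanishes near $b$, a contradiction.

In Case B, (5.8) says in the disc that $1-|\varphi(z)|\le C(1-|z|)$ near a boundary point. By reflection, $\chi$ is meromorphic near $b$ and real on $\mathbb R$ there. Since $b\in\operatorname{supp}\tilde\mu$, the point $b$ is a pole, with $\chi(b-)=+\infty$ and $\chi(b+)=-\infty$.

Fix $x$ slightly larger than $b$, let $v\to x$, and put $v'=\chi^{-1}(\chi(v))$. Then $v'$ tends to a point less than $b$, and $\|\tilde K_{v'}\|\asymp\|\tilde K_v\|$. Orthogonality gives $\liminf\|\nu_v-\nu_{v'}\|/\|\tilde K_v\|\ge1$. On the other hand,
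$$(\bar\lambda-C_\chi^*)(\nu_v-\nu_{v'})=\bar\lambda^{l+1}\big(\tilde K_{v_{-l}}-\tilde K_{v'_{-l}}\big).$$
For large $l$ this contradicts (5.1) and (5.7).

So some orbit never stops, and $\varphi$ has positive step. As explained at the start of this section, this proves (c), and the theorem is complete. ∎
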